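\documentclass[10pt]{amsart}

\usepackage{amsthm, amsmath, amssymb}

\numberwithin{equation}{section}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}

\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Da}{\mathcal{D}_a}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Hankel forms on the Dirichlet space of the polydisc]
{A Nehari theorem for the Dirichlet space of the polydisc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the symbols of bounded Hankel forms on the Dirichlet space
of the polydisc, in every dimension, by a Carleson measure condition. In one
variable this is a theorem of Arcozzi, Rochberg, Sawyer and Wick. The new
ingredients are an inequality which dominates all mixed paraproducts by the
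pure one, and holomorphic cut-off functions which replace indicator functions
in a testing argument of local $T(b)$ type. The proof also covers a range of
weighted Dirichlet spaces.
\end{abstract}

\maketitle

\section{Introduction}

A Hankel form is a bilinear form which depends only on the product of its
arguments. By Nehari's theorem \cite{N} and Fefferman's duality theorem, such
a form is bounded on the Hardy space of the disc exactly when the derivative
of its symbol generates a Carleson measure. The analogous statement for the
Dirichlet space of the disc was proved by Arcozzi, Rochberg, Sawyer and Wick
\cite{ARSW}, after work of Rochberg and Wu \cite{RW} on a related
unsymmetric form. Cascante and Ortega \cite{CO} gave a second proof. The
real variable counterpart is the criterion of Maz'ya and Verbitsky \cite{MV}
for form boundedness of Schr\"odinger operators.

On product domains the question is more delicate. For the Hardy space of the
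bidisc it was studied in \cite{FS} and \cite{FL}, but a gap was later found
in the proof of the lower bound in \cite{FL}; see the discussion in
\cite{MPVZ}. For the Dirichlet space of the polydisc the Carleson measures
are now understood \cite{AMPS}, \cite{AMPVZ}, \cite{MPVZ}, \cite{PP}. We are
not aware of a characterization of the bounded Hankel forms, even on the
bidisc.

The purpose of this paper is to give such a characterization in all
dimensions.

Let $\D$ be the unit disc, let $I_n=\{1,\dots,n\}$, and fix a tuple
$a=(a_j)_{j\in I_n}$ with
\begin{equation}\label{range}
a_j\ge 0,\qquad a_1+\dots+a_n<1.
\end{equation}
Let $\lambda_j$ be the probability measure
$\pi^{-1}(1+a_j)(1-|z|^2)^{a_j}\,dx\,dy$ on $\D$, and let $\lambda$ be the
product of these measures. We write $L^2$ for $L^2(\D^n,\lambda)$ and
$\|\cdot\|_2$ for its norm. Put
$$R_j=z_j\frac{\partial}{\partial z_j},\qquad D_j=1+R_j,\qquad D=D_1\cdots D_n.$$
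The space $\Da$ consists of the holomorphic functions $f$ on $\D^n$ with
$Df\in L^2$, with inner product and norm
$$\langle f,g\rangle=\int Df\,\overline{Dg}\,d\lambda,\qquad \|f\|=\|Df\|_2.$$
The square of this norm is comparable to
$\sum_k|\hat f(k)|^2\prod_j(k_j+1)^{1-a_j}$. Thus $a=0$ gives the classical
Dirichlet space of the polydisc.

Let $\Oc$ be the algebra of functions holomorphic near the closed polydisc.
It is dense in $\Da$. To a symbol $b\in\Da$ we attach two numbers, possibly
infinite.
\begin{enumerate}
\item[(i)] {\it The Hankel norm.} For $f,g\in\Oc$ let
$H_b(f,g)=\langle fg,b\rangle$. Then $\|H_b\|$ is the best constant in
$$|H_b(f,g)|\le \|H_b\|\,\|f\|\,\|g\|.$$
\item[(ii)] {\it The Carleson norm.} The number $\|b\|_{\X}$ is the best
constant in
$$\|f\,Db\|_2\le \|b\|_{\X}\|f\|,\qquad f\in\Da.$$
\end{enumerate}
We let $\X$ be the space of symbols with $\|b\|_\X<\infty$, that is, those
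for which $|Db|^2d\lambda$ is a Carleson measure for $\Da$. Our main result
is the following.

\begin{thm}[Nehari theorem for Dirichlet spaces of the polydisc]\label{main}
Let $n\ge1$ and assume \eqref{range}. There is a constant $C$, depending
only on $n$ and $a$, such that for every $b\in\Da$
\begin{equation}\label{mainbound}
C^{-1}\|b\|_{\X}\le\|H_b\|\le C\|b\|_{\X}.
\end{equation}
Moreover, $H_b$ is compact if and only if $f\mapsto f\,Db$ is a compact
operator from $\Da$ to $L^2$.
\end{thm}

For $n=1$ and $a=0$ this is the theorem of \cite{ARSW} in a slightly
different normalization, and we claim novelty only for $n\ge2$. There each
inequality in \eqref{mainbound} meets an obstacle which is absent in one
variable. For $S\subseteq I_n$ write $S'=I_n\setminus S$,
$D_S=\prod_{j\in S}D_j$ and $R_S=\prod_{j\in S}R_j$, an empty product being
the identity. The Leibniz rule reads
\begin{equation}\label{leibniz}
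D(fg)=\sum_{S\subseteq I_n}D_Sf\cdot R_{S'}g.
\end{equation}
The Cauchy--Schwarz inequality bounds the contribution of $S=\emptyset$ and
$S=I_n$ to $H_b$ in terms of $\|b\|_\X$. It does not apply to the other
$2^n-2$ terms, the mixed paraproducts, in which both functions are
differentiated. For the lower bound one wants a function which is close to
one on a given set and whose norm is controlled by the capacity of the set.
The one variable constructions use the maximum principle for potentials,
which fails in several parameters \cite{AMPS}.

By duality, Theorem \ref{main} yields a factorization theorem. Let
$\Da\odot\Da$ be the space of functions $F=\sum_i f_ig_i$ with
$f_i,g_i\in\Da$ and $\sum_i\|f_i\|\|g_i\|<\infty$, normed by the infimum of
these sums.

\begin{thm}[Weak factorization]\label{factor}
Assume \eqref{range}. Under the pairing $\langle\cdot,\cdot\rangle$, the dual
of $\Da\odot\Da$ is $\X$. A holomorphic function $F$ belongs to $\Da\odot\Da$
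if and only if
$$DF=\sum_i f_ih_i,\qquad \sum_i\|f_i\|\,\|h_i\|_2<\infty,$$
with $f_i\in\Da$ and holomorphic $h_i\in L^2$. The infimum of the last sum is
an equivalent norm.
\end{thm}

The absorption step in the lower bound is taken from the multilinear local $T(b)$ theorem of
Mirek and Thiele \cite{MT}. They test a form on general functions in every
slot, allow each testing function to depend on the choices made before it,
and arrive at an inequality in which an a priori finite best constant can be
absorbed. This suits spaces of holomorphic functions, which contain no
indicator functions. Our proof resembles this scheme in two places, though we invoke no theorem
of \cite{MT}. For the upper bound, the two arguments of a mixed paraproduct
determine a single function on which the pure paraproduct is tested, see
Lemma \ref{mixed}. For the lower bound, a compact set determines a pair of
testing functions, arranged so that the first is small wherever the second
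differs appreciably from one. An absorption argument is also central in
\cite{ARSW}.

Several other ingredients have a history. Equilibrium potentials are used as
testing functions in \cite{MV} and \cite{CO}, and holomorphic potentials go
back at least to \cite{CV}. Composing a potential with a cut-off is the
method of smooth truncation of Maz'ya, Adams and Dahlberg, see
\cite[Chapter 3]{AH}. The capacitary description of Carleson measures on the
bidisc is due to Arcozzi, Mozolyako, Perfekt and Sarfatti \cite{AMPS}. A
description by testing on single boxes was obtained for two and three
parameters in \cite{AMPVZ} and \cite{MPVZ}, and for any number of parameters
by Paparizos and Psaromiligkos \cite{PP}. These results can be used to verify
the condition $b\in\X$. Our proof needs only the capacitary description,
Lemma \ref{capacitary}, which is known in substance and which we prove for
completeness.

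Our substitute for the maximum principle is Lemma \ref{products}, a bound for
products of derivatives of an equilibrium potential. We deduce it from
moment estimates for a product of independent percolations. The link between
energy on a single tree and percolation is that of Lyons \cite{L}.

Condition \eqref{range} keeps the values of the holomorphic potentials in a
proper subsector of the right half plane. Our method says nothing about the
validity of \eqref{mainbound} when $a_1+\dots+a_n\ge1$.

\section{Proof of the Nehari theorem}

\subsection{General setup}

The letters $C$ and $c$, and the constants implied by $\lesssim$ and
$\approx$, are positive and depend only on $n$ and $a$.

For $z,w\in\D$ put $\delta(z,w)=|1-z\overline w|$. We have
$$\max(1-|z|,\,1-|w|,\,|z-w|)\le\delta(z,w)<2.$$
Since $\delta(z,\zeta)\le\delta(z,w)+|w-\zeta|$, the function $\delta$ obeys
the triangle inequality. Also
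$\lambda_j\{w:\delta(z,w)<s\}\lesssim s^{2+a_j}$, so that for every
nonincreasing function $\omega\ge0$
\begin{equation}\label{polar}
\int_\D\omega(\delta(z,w))\,d\lambda_j(w)\lesssim\int_0^2\omega(s)s^{1+a_j}\,ds.
\end{equation}
For $0<s\le2$ define
$$t_j(s)=s^{-1-a_j},\qquad
k_j(s)=\begin{cases}s^{-a_j},&a_j>0,\\ \log(4/s),&a_j=0,\end{cases}$$
and write $t_j(z,w)$ and $k_j(z,w)$ for the values at $s=\delta(z,w)$. Fix
numbers $\gamma_j$ with $a_j<\gamma_j<(1+a_j)/2<1$. Then
$1\lesssim k_j\lesssim t_j$, and
\begin{equation}\label{doubling}
k_j(\tilde s)\le k_j(s)\lesssim(\tilde s/s)^{\gamma_j}k_j(\tilde s),
\qquad s\le\tilde s.
\end{equation}

We claim that for $2\le p\le2n+2$ and $\zeta_1,\dots,\zeta_p\in\D$
\begin{equation}\label{star}
\int_\D t_j(z,\zeta_1)t_j(z,\zeta_2)\prod_{l=3}^pk_j(z,\zeta_l)\,d\lambda_j(z)
\lesssim\sum_{r=1}^p\prod_{l\ne r}k_j(\zeta_r,\zeta_l).
\end{equation}
Fix $r$ and consider those $z$ for which $s=\delta(z,\zeta_r)$ is the least
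of the numbers $\delta(z,\zeta_l)$. With $s_l=\delta(\zeta_r,\zeta_l)$ we
have there $\delta(z,\zeta_l)\ge\max(s,s_l/2)$. In particular
$k_j(z,\zeta_l)\lesssim k_j(s_l)$, and we use this for all $l\ge3$ other than
$r$. If $r=1$, then by \eqref{polar} the integral of the remaining factors is
at most a constant times
$$\int_0^2(s+s_2)^{-1-a_j}\,ds\lesssim k_j(s_2).$$
The case $r=2$ is symmetric. If $r\ge3$, we may assume $s_1\le s_2$. Using
$t_j(z,\zeta_1)\le t_j(s)$, we are left with
$$\int_0^2k_j(s)(s+s_2)^{-1-a_j}\,ds\lesssim k_j(s_2)^2\le k_j(s_1)k_j(s_2),$$
where we have split the integral at $s_2$ and applied \eqref{doubling}. This
proves \eqref{star}.

For $p=2$ the estimate can be reversed:
\begin{equation}\label{green}
\int_\D t_j(z,\zeta_1)t_j(z,\zeta_2)\,d\lambda_j(z)\approx k_j(\zeta_1,\zeta_2).
\end{equation}
Indeed, let $\zeta_1=|\zeta_1|e^{i\theta}$ and $s_2=\delta(\zeta_1,\zeta_2)$.
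If $z=(1-s)e^{i\vartheta}$ with $|\vartheta-\theta|<s<1/2$, then
$\delta(z,\zeta_1)$ and $\delta(z,\zeta_2)$ are at most $2(s+s_2)$. These $z$
contribute at least
$c\int_0^{1/2}s^{1+a_j}(s+s_2)^{-2-2a_j}ds\gtrsim k_j(s_2)$.

Let $T_j$ be the integral operator in the $j$-th variable with kernel $t_j$
with respect to $\lambda_j$. Put $T_S=\prod_{j\in S}T_j$ and $T=T_{I_n}$. By
\eqref{polar} these operators are bounded on $L^\infty$ and on $L^2$. They
are self-adjoint and commute. For $\beta\in L^2$ define
$$[\beta]=\sup\{\|\beta\,Th\|_2:\ \|h\|_2\le1\}.$$
This quantity is monotone in $|\beta|$, and by duality it is also the norm of
$h\mapsto T(|\beta|h)$ on $L^2$.

We use two facts from \cite[Chapter 1]{HKZ}. First, for $\alpha>-1$ the
orthogonal projection onto the holomorphic functions, in the $L^2$ space of
the probability measure $\pi^{-1}(1+\alpha)(1-|z|^2)^{\alpha}dx\,dy$, has the
kernel $(1-z\overline w)^{-2-\alpha}$. Second, by the Forelli--Rudin
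estimates \cite[Theorem 1.9]{HKZ}, the kernel
\begin{equation}\label{FR}
\frac{(1-|z|)^{\sigma}(1-|w|)^{\tau}}{\delta(z,w)^{2+a_j+\sigma+\tau}},
\qquad \sigma,\tau>-\frac{1+a_j}2,
\end{equation}
defines a bounded operator on $L^2(\lambda_j)$. Both facts pass to products
by Fubini's theorem.

In one variable, $D_j^{-1}f(z)=\int_0^1f(rz)\,dr$. Since
$|1-rz\overline w|\gtrsim1-r+\delta(z,w)$, we have for each fixed $q>1$
\begin{equation}\label{primitive}
|D_j^{-1}(1-z\overline w)^{-q}|\le C_q\,\delta(z,w)^{1-q}.
\end{equation}
Applying this to the reproducing formula for $D_Sf$ in the variables of $S$
gives
\begin{equation}\label{majorant}
|f|\lesssim T_S|D_Sf|,\qquad f\in\Oc.
\end{equation}

Now let $\nu$ be a finite positive measure with compact support in $\D^n$ and
total mass $|\nu|$. Define
$$u_S^\nu(z)=\int\prod_{j\in S}t_j(z_j,\zeta_j)\prod_{j\in S'}k_j(z_j,\zeta_j)\,d\nu(\zeta),$$
and define the potential and the energy of $\nu$ by
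$$T\nu=u^\nu_{I_n},\qquad U^\nu=T(T\nu),\qquad
\mathcal E(\nu)=\|T\nu\|_2^2=\int U^\nu d\nu.$$
We have $u^\nu_S\lesssim u^\nu_{\tilde S}$ for $S\subseteq\tilde S$, and
$U^\nu\approx u^\nu_\emptyset$ by \eqref{green}. The triangle inequality
gives $\delta(w,\zeta)\le2\delta(z,\zeta)\delta(z,w)/(1-|z|)$ on $\D$. With
\eqref{doubling} this yields
\begin{equation}\label{harnack}
U^\nu(z)\lesssim U^\nu(w)\prod_{j=1}^n
\Big(\frac{\delta(z_j,w_j)}{1-|z_j|}\Big)^{\gamma_j},\qquad z,w\in\D^n.
\end{equation}

Choose $\Lambda>0$ with $a_1+\dots+a_n+n/\Lambda<1$ and put
$$\kappa_j(z,\zeta)=\begin{cases}(1-z\overline\zeta)^{-a_j},&a_j>0,\\
\Lambda+\log\big(4/(1-z\overline\zeta)\big),&a_j=0,\end{cases}
\qquad
\varphi^\nu(z)=\int\prod_{j=1}^n\kappa_j(z_j,\zeta_j)\,d\nu(\zeta).$$
Then $|\kappa_j|\approx k_j$ and $|R_j\kappa_j|\le t_j$. The argument of
$\kappa_j$ is bounded in modulus by $\pi a_j/2$ in the first case and by
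$\pi/(2\Lambda)$ in the second. These bounds add up to less than $\pi/2$.
Hence the holomorphic potential $\varphi^\nu\in\Oc$ satisfies
\begin{equation}\label{holpot}
\re\varphi^\nu\ge c\,U^\nu,\qquad |R_S\varphi^\nu|\lesssim u_S^\nu,\qquad
\|\varphi^\nu\|^2\lesssim\mathcal E(\nu).
\end{equation}

A first consequence, familiar from \cite{AMPS} and \cite{MPVZ}, is that
\begin{equation}\label{equiv}
[\beta]\approx\sup\{\|\beta f\|_2:\ f\in\Da,\ \|f\|\le1\}.
\end{equation}
Call the right-hand side $Y$. By \eqref{majorant} and density,
$Y\lesssim[\beta]$. Conversely, let $h\ge0$ be bounded with compact support
and let $d\nu=|\beta|h\,d\lambda$. By \eqref{holpot},
$$\mathcal E(\nu)\lesssim\int|\varphi^\nu\beta|\,h\,d\lambda
\lesssim Y\mathcal E(\nu)^{1/2}\|h\|_2.$$
Thus $\|T(|\beta|h)\|_2\lesssim Y\|h\|_2$, which proves \eqref{equiv}. In
particular $[Db]\approx\|b\|_\X$.

Finally, let $E\subset\D^n$ be compact and nonempty. The kernel of $T^2$ is
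continuous on $E\times E$ and bounded below by $c$. So the energy attains a
positive minimum among the probability measures on $E$. By the first
variation, the potential of a minimizer is at least this minimum on $E$, and
equals it on the support. Rescaling, we obtain a measure $\nu_E$ on $E$ with
\begin{equation}\label{equilibrium}
U^{\nu_E}\ge1\ \text{on }E,\qquad U^{\nu_E}=1\ \text{on }\operatorname{supp}\nu_E.
\end{equation}
We put $\capa(E)=|\nu_E|=\mathcal E(\nu_E)$ and note that
$\capa(E)\lesssim1$. For the empty set we take $\nu_E=0$.

\subsection{The mixed paraproducts and the upper bound}

\begin{lem}\label{mixed}
For every $S\subseteq I_n$ and all nonnegative $\beta,\phi,\psi\in L^2$,
$$\int\beta\,(T_{S'}\phi)(T_S\psi)\,d\lambda\le[\beta]\,\|\phi\|_2\|\psi\|_2.$$
\end{lem}

\begin{proof}
By monotone convergence we may assume that $\beta,\phi,\psi$ are bounded. Put
$$W=(T_{S'}\phi)(T_S\psi),\qquad Y=\int\beta W\,d\lambda<\infty.$$
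For $\varepsilon>0$ we use the testing function
$$v=\beta\,(\beta W)^{1/2}+\varepsilon.$$
The Cauchy--Schwarz inequality gives the pointwise bound
$$(T_S\psi)^2\le T_S\Big(\frac{\psi^2}{T_Sv}\Big)\cdot T_S^2v.$$
Since $T_S$ is self-adjoint, it follows that
\begin{equation}\label{schur}
\int\frac{v\,(T_S\psi)^2}{T_S^2v}\,d\lambda
\le\int v\,T_S\Big(\frac{\psi^2}{T_Sv}\Big)d\lambda=\|\psi\|_2^2.
\end{equation}
The same holds with $S'$ and $\phi$ in place of $S$ and $\psi$. Since $T_S$
and $T_{S'}$ commute and have product $T$,
\begin{equation}\label{exchange}
\int(T_S^2v)(T_{S'}^2v)\,d\lambda=\|Tv\|_2^2.
\end{equation}
Now
$$(\beta W)^3\le v^2W^2=\frac{v\,(T_{S'}\phi)^2}{T_{S'}^2v}\cdot
\frac{v\,(T_S\psi)^2}{T_S^2v}\cdot(T_S^2v)(T_{S'}^2v).$$
Take cube roots, integrate, and apply H\"older's inequality with three equal
exponents. By \eqref{schur} and \eqref{exchange} we get
$Y^3\le\|\phi\|_2^2\|\psi\|_2^2\|Tv\|_2^2$. As $\varepsilon\to0$, the last
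factor tends to
$$\big\|T\big(\beta(\beta W)^{1/2}\big)\big\|_2^2\le[\beta]^2\,Y.$$
Cancelling one power of $Y$ finishes the proof.
\end{proof}

Let $f,g\in\Oc$. By \eqref{majorant},
$$|D_Sf|\lesssim T_{S'}|Df|,\qquad |R_{S'}g|\lesssim T_S|D_SR_{S'}g|,$$
and $\|D_SR_{S'}g\|_2\le\|g\|$ by orthogonality of the monomials. So
\eqref{leibniz} and Lemma \ref{mixed} give
\begin{equation}\label{upper}
\int|D(fg)|\,|\beta|\,d\lambda\lesssim[\beta]\,\|f\|\,\|g\|
\end{equation}
for every $\beta\in L^2$. The choice $\beta=Db$ proves the second inequality
in \eqref{mainbound}.

\subsection{The first testing function}\label{first}

We turn to the first inequality in \eqref{mainbound}. For $0<r<1$ write
$f_r(z)=f(rz)$. Then $H_{b_r}(f,g)=H_b(f_r,g_r)$, so $\|H_{b_r}\|\le\|H_b\|$.
By Fatou's lemma, $\|b\|_\X\le\liminf_{r\to1}\|b_r\|_\X$. We may therefore
assume that $b\in\Oc$.

Put $M=n+1$ and
$$\Pi h(z)=\int\prod_{j=1}^n\frac{1+a_j+M}{1+a_j}\,
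\frac{(1-|w_j|^2)^M}{(1-z_j\overline{w}_j)^{2+a_j+M}}\;h(w)\,d\lambda(w).$$
This is the Bergman projection for the exponents $a_j+M$. It fixes the
holomorphic functions in $L^2$, and it is bounded on $L^2$ by \eqref{FR}. Let
$\Pi^*$ be its adjoint in $L^2$ and define
$$\beta=\Pi^*Db,\qquad A=[\beta].$$
Since $Db$ is bounded, \eqref{polar} with
$\omega(s)=\max(s,1-|w_j|)^{-2-a_j-M}$ shows that $\beta$ is bounded. Hence
$A$ is finite. Our aim is to prove $A\lesssim\|H_b\|$. For $f\in\Da$ we have
$\Pi Df=Df$, and so
\begin{equation}\label{pairing}
\langle f,b\rangle=\int Df\,\overline\beta\,d\lambda.
\end{equation}

Fix a nonempty compact set $E\subset\D^n$ and abbreviate
$$\nu=\nu_E,\qquad U=U^\nu,\qquad\varphi=\varphi^\nu,\qquad
B=\|\one_E\beta\|_2.$$
The first testing function is
$$F=D^{-1}\Pi(\one_E\beta).$$
It belongs to $\Oc$ because $E$ is compact, and by the definition of $\beta$
\begin{equation}\label{mean}
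\langle F,b\rangle=\int\Pi(\one_E\beta)\,\overline{Db}\,d\lambda=B^2.
\end{equation}

We claim that $F$ is small where $U$ is small. More precisely, for every
$S\subseteq I_n$ there is a function $\phi_S\ge0$ such that
\begin{equation}\label{decay}
|D_SF|\lesssim\min(1,U)^M\,T_{S'}\phi_S,\qquad\|\phi_S\|_2\lesssim B.
\end{equation}
Write $\delta_j=\delta(z_j,w_j)$. Since
$D_SF=D_{S'}^{-1}\Pi(\one_E\beta)$, estimate \eqref{primitive} gives
$$|D_SF(z)|\lesssim\int_E\Big(\prod_{j=1}^n\frac{1-|w_j|}{\delta_j}\Big)^M
\prod_{j\in S}\delta_j^{-2-a_j}\prod_{j\in S'}\delta_j^{-1-a_j}\,
|\beta(w)|\,d\lambda(w).$$
Each ratio $(1-|w_j|)/\delta_j$ is at most one. For $w\in E$ we have
$U(w)\ge1$. Thus \eqref{harnack}, with $z$ and $w$ interchanged, and
$\gamma_j<1$ imply
$$\prod_{j=1}^n\frac{1-|w_j|}{\delta_j}\lesssim\min(1,U(z)).$$
Let $\phi_S$ be obtained from $\one_E|\beta|$ by applying the operators with
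kernels $\delta_j^{-2-a_j}$ for $j\in S$. These are bounded on $L^2$ by
\eqref{FR}, and \eqref{decay} follows.

\subsection{The second testing function}

Let $N\ge1$ be a parameter. No implied constant will depend on it. The second
testing function is the holomorphic cut-off
$$g=1-e^{-N\varphi}\in\Oc.$$
For a partition $\pi=\{S_1,\dots,S_m\}$ of a nonempty set
$\tilde S\subseteq I_n$ into nonempty blocks, write $|\pi|=m$ and
$$\Phi_\pi=\prod_{l=1}^mR_{S_l}\varphi.$$
The $R_j$ are commuting derivations, so
\begin{equation}\label{chain}
R_{\tilde S}\,e^{-N\varphi}=e^{-N\varphi}\sum_\pi(-N)^{|\pi|}\Phi_\pi,
\end{equation}
where the sum runs over all partitions of $\tilde S$.

Suppose that $S$, which may be empty, is disjoint from $\tilde S$. By the
Leibniz rule, $D_S\Phi_\pi$ is a sum of boundedly many products
$\prod_{l=1}^mR_{V_l}\varphi$ with pairwise disjoint sets $V_l$. By
\eqref{holpot}, \eqref{equilibrium} and Lemma \ref{products} below,
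\begin{equation}\label{Phi}
\|D_S\Phi_\pi\|_2\lesssim\capa(E)^{1/2}.
\end{equation}

Since $\re\varphi\ge0$, we have $|e^{-N\varphi}|\le1$ and
$|g|\le N|\varphi|$. Write $Dg=\sum_{\tilde S\subseteq I_n}R_{\tilde S}\,g$.
We use \eqref{holpot} for the term $\tilde S=\emptyset$, and \eqref{chain}
and \eqref{Phi} with $S=\emptyset$ for the other terms. This gives
\begin{equation}\label{normg}
\|g\|\lesssim N^n\capa(E)^{1/2}.
\end{equation}

\subsection{The main estimate}\label{mainest}

Inserting $F=Fg+Fe^{-N\varphi}$ in \eqref{mean}, we write $B^2$ as the sum of
$H_b(F,g)$ and
\begin{equation}\label{error}
\langle Fe^{-N\varphi},b\rangle.
\end{equation}
By \eqref{decay} with $S=I_n$ we have $\|F\|\lesssim B$. With \eqref{normg}
this gives
$$|H_b(F,g)|\lesssim N^n\|H_b\|\,B\capa(E)^{1/2}.$$
In the next subsection we show that
\begin{equation}\label{errorbound}
|\langle Fe^{-N\varphi},b\rangle|\lesssim N^{-1}A\,B\capa(E)^{1/2}.
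\end{equation}
Together these estimates give
$$\|\one_E\beta\|_2\lesssim\big(N^n\|H_b\|+N^{-1}A\big)\capa(E)^{1/2}.$$
As $E$ was arbitrary, Lemma \ref{capacitary} below yields
$$A\le CN^n\|H_b\|+CN^{-1}A.$$
We choose $N=\max(1,2C)$. Since $A$ is finite, we conclude that
$A\lesssim\|H_b\|$.

It remains to pass from $\beta$ back to $Db$. By \eqref{pairing}, $Db$ is the
orthogonal projection of $\beta$ onto the holomorphic functions in $L^2$.
Hence \eqref{harnack} gives
$$U(z)|Db(z)|\lesssim\int\prod_{j=1}^n
\frac{(1-|z_j|)^{-\gamma_j}}{\delta(z_j,w_j)^{2+a_j-\gamma_j}}\;
U(w)|\beta(w)|\,d\lambda(w).$$
Since $\gamma_j<(1+a_j)/2$, this is a product of kernels of the form
\eqref{FR}. Recalling that $U=T(T\nu)$, we obtain
$$\|\one_EDb\|_2\le\|U\,Db\|_2\lesssim\|U\beta\|_2\le A\capa(E)^{1/2}.$$
A second application of Lemma \ref{capacitary} shows that
\begin{equation}\label{back}
\|b\|_\X\approx[Db]\lesssim A.
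\end{equation}
This proves the first inequality in \eqref{mainbound}.

\subsection{Estimate of the term \eqref{error}}

By \eqref{pairing} and \eqref{leibniz}, the modulus of \eqref{error} is at
most
\begin{equation}\label{errorsum}
\sum_{S\subseteq I_n}\int|\beta|\,|D_SF|\,|R_{S'}e^{-N\varphi}|\,d\lambda.
\end{equation}
Here the relation between the two testing functions enters. By \eqref{decay}
the function $D_SF$ carries a factor $U^{n+1}$, while
$|e^{-N\varphi}|\le e^{-cNU}$ by \eqref{holpot}.

First let $S=I_n$. We have $U^{n+1}e^{-cNU}\lesssim N^{-n}U$. So the
corresponding term in \eqref{errorsum} is at most a constant times
$$N^{-n}\int|\beta|\,\phi_S\,U\,d\lambda\le N^{-n}\|\phi_S\|_2\|U\beta\|_2
\lesssim N^{-1}A\,B\capa(E)^{1/2}.$$

Now let $S\ne I_n$, and expand $R_{S'}e^{-N\varphi}$ by \eqref{chain}. A
partition $\pi$ of $S'$ has at most $n$ blocks, so that
$$N^{|\pi|}U^{n+1}e^{-cNU}\lesssim N^{-1}.$$
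Moreover $|\Phi_\pi|\lesssim T_S|D_S\Phi_\pi|$ by \eqref{majorant}. Hence the
corresponding term in \eqref{errorsum} is at most a constant times
$$N^{-1}\sum_\pi\int|\beta|\,(T_{S'}\phi_S)\big(T_S|D_S\Phi_\pi|\big)\,d\lambda.$$
By Lemma \ref{mixed}, \eqref{decay} and \eqref{Phi}, each of these integrals
is at most $CAB\capa(E)^{1/2}$. This proves \eqref{errorbound}.

\subsection{Compactness and weak factorization}

Suppose that $H_b$ is compact. The dilations $f\mapsto f_r$ are self-adjoint
contractions converging strongly to the identity, so $\|H_b-H_{b_r}\|\to0$.
By \eqref{mainbound}, $\|b-b_r\|_\X\to0$. Each map $f\mapsto f\,Db_r$ is
compact, because $Db_r$ is bounded and the inclusion $\Da\subset L^2$ is
compact. Therefore $f\mapsto f\,Db$ is compact.

Conversely, suppose that $f\mapsto f\,Db$ is compact, and let the compact
sets $K$ increase to $\D^n$. Then $[\one_{\D^n\setminus K}Db]\to0$ by
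\eqref{equiv}. By \eqref{upper}, $H_b$ is the norm limit of the forms
$\int_KD(fg)\overline{Db}\,d\lambda$. These forms are compact, since a weakly
null sequence in $\Da$ tends to zero locally uniformly with all its
derivatives. This proves the last assertion of Theorem \ref{main}.

To prove Theorem \ref{factor}, let $\|H'_b\|$ be the best constant in
$$\Big|\int fh\,\overline{Db}\,d\lambda\Big|\le\|H_b'\|\,\|f\|\,\|h\|_2,
\qquad f,h\in\Oc.$$
For $n=1$ this is the form considered in \cite{RW}. Clearly
$\|H'_b\|\le\|b\|_\X$. For the converse we may again assume $b\in\Oc$, and we
use the notation of Section \ref{first}. The real part of $\varphi$ has a
positive lower bound, so $h=DF/\varphi$ belongs to $\Oc$. By \eqref{decay}
and \eqref{holpot}, $\|h\|_2\lesssim B$. Thus \eqref{mean} gives
$$B^2=\int\varphi h\,\overline{Db}\,d\lambda\lesssim\|H'_b\|\,B\capa(E)^{1/2}.$$
By Lemma \ref{capacitary} and \eqref{back}, $\|b\|_\X\lesssim\|H'_b\|$.
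Consequently
\begin{equation}\label{three}
\|H_b\|\approx\|b\|_\X\approx\|H'_b\|.
\end{equation}

The two norms in Theorem \ref{factor} define Banach spaces of holomorphic
functions. In both, norm convergence implies locally uniform convergence,
$\Da$ is boundedly included, and $\Oc$ is dense. So a bounded functional on
either space has the form $\langle\cdot,b\rangle$ on $\Oc$ for some
$b\in\Da$, and its norm is at least $\|H_b\|$, respectively $\|H'_b\|$.
Conversely, let $G\in\Oc$ have a representation $G=\sum_if_ig_i$ as in the
definition of $\Da\odot\Da$. The dilated series converges uniformly near the
closed polydisc, hence in $\Da$, and so
$$|\langle G_r,b\rangle|\le\|H_b\|\sum_i\|f_i\|\|g_i\|.$$
Letting $r\to1$, we see that the norm of $\langle\cdot,b\rangle$ on the first
space equals $\|H_b\|$. In the same way its norm on the second space equals
$\|H'_b\|$. By \eqref{three} both duals are $\X$. By the Hahn--Banach theorem
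the two norms are equivalent on $\Oc$, and therefore the spaces coincide.

\subsection{Two lemmas via percolation}

It remains to prove the two lemmas on potentials used above. Their proofs
rely only on the general setup and on two martingale inequalities, for which
see \cite{B}. First, for $1<p<\infty$, changing the signs of the terms in a
finite sum of martingale differences changes its $L^p$ norm by at most a
factor depending on $p$. Second, for an increasing sequence of
$\sigma$-algebras $\mathcal F_i$, random variables $Z_i\ge0$ and
$1\le q<\infty$, one has the dual form of Doob's inequality
\begin{equation}\label{doob}
\Big\|\sum_i\E(Z_i\mid\mathcal F_i)\Big\|_{L^q}\le C_q\Big\|\sum_iZ_i\Big\|_{L^q}.
\end{equation}

\begin{lem}\label{products}
Let $\nu$ be a finite positive measure with compact support in $\D^n$, and
assume $U^\nu\le1$ on the support of $\nu$. Let $1\le m\le n+1$, and let
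$S_1,\dots,S_m$ be pairwise disjoint, possibly empty, subsets of $I_n$. Then
$$\int\prod_{l=1}^m(u^\nu_{S_l})^2\,d\lambda\lesssim|\nu|.$$
\end{lem}

\begin{proof}
Enlarging $S_1$, we may assume that the sets cover $I_n$. Put $p=2m$ and
expand the integrand as an integral over points $\zeta^1,\dots,\zeta^p$ of
$\D^n$. In each coordinate $j$, exactly two of these points appear in a
kernel $t_j$, and the others in a kernel $k_j$. By \eqref{star} it suffices
to prove, for any $r_1,\dots,r_n\in\{1,\dots,p\}$, that
\begin{equation}\label{stars}
\int\prod_{j=1}^n\prod_{l\ne r_j}k_j(\zeta_j^{r_j},\zeta_j^l)\,
d\nu(\zeta^1)\cdots d\nu(\zeta^p)\lesssim|\nu|.
\end{equation}
This is immediate if all $r_j$ are equal. In general we dominate the
integrand by an expression which does not depend on the $r_j$.

Fix a coordinate $j$. Put $\ell_i=\lceil i/a_j\rceil$ if $a_j>0$, and
$\ell_i=2^i-1$ if $a_j=0$. Then $0=\ell_0<\ell_1<\cdots$ and
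$k_j(2^{-\ell_i})\approx2^i$. Given a point $\theta$ of the unit circle,
divide the circle into $2^{\ell_i}$ equal half-open arcs, starting at
$\theta$. A box of level $i\ge1$ is the set of $z\in\D$ with
$1-|z|\le2^{-\ell_i}$ and with $z/|z|$ in a given one of these arcs. The only
box of level zero is $\D$. The boxes containing a given point form a finite
chain. Let $K_j^\theta(z,\zeta)=2^i$, where $i$ is the largest level of a box
containing both $z$ and $\zeta$. Two points in a box of level $i$ satisfy
$\delta(z,\zeta)\lesssim2^{-\ell_i}$, so
\begin{equation}\label{treeupper}
K_j^\theta\lesssim k_j.
\end{equation}

For a converse, choose $\theta$ uniformly at random and let $0<\rho<1$. Given
$z$ and $\zeta$, let $i$ be the largest positive integer with
$\delta(z,\zeta)\le\rho2^{-\ell_i}$, or let $i=0$ if there is none. Then
$k_j(z,\zeta)\lesssim\rho^{-1}2^i$ by \eqref{doubling}. If $i\ge1$, then
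$1-|z|$ and $1-|\zeta|$ are at most $2^{-\ell_i}$, and the angle between $z$
and $\zeta$ is at most $C\rho2^{-\ell_i}$. So the two points share a box of
level $i$ with probability at least $1-C\rho$. Taking $\rho$ to be a small
multiple of $1/p$, we can arrange this for $p-1$ given pairs simultaneously
with probability at least $1/2$. Hence, for $\zeta_1,\dots,\zeta_p\in\D$ and
any $r$,
\begin{equation}\label{treelower}
\prod_{l\ne r}k_j(\zeta_r,\zeta_l)\lesssim
\E_\theta\prod_{l\ne r}K_j^\theta(\zeta_r,\zeta_l).
\end{equation}

For fixed $\theta$, attach independent uniform random signs $\epsilon_I$ to
the boxes $I$ of positive level, and put
$$\xi_j(z)=\prod_{I\ni z}(1+\epsilon_I).$$
Here and in the next display the products run over boxes of positive level.
If $N_I$ is the number of indices $l$ with $\zeta_l\in I$, then
\begin{equation}\label{correlation}
\E\prod_{l=1}^p\xi_j(\zeta_l)=\prod_{I:\,N_I\ge1}2^{N_I-1}
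\ge\prod_{I\ni\zeta_r}2^{N_I-1}=\prod_{l\ne r}K_j^\theta(\zeta_r,\zeta_l).
\end{equation}
Carry out this construction independently in each coordinate, and set
$$L=\int\prod_{j=1}^n\xi_j(\zeta_j)\,d\nu(\zeta).$$
By \eqref{treelower} and \eqref{correlation}, the left-hand side of
\eqref{stars} is at most $C\,\E_\theta\E L^p$, where now
$\theta=(\theta_1,\dots,\theta_n)$. We fix $\theta$ and show that
$\E L^p\lesssim|\nu|$. Only finitely many signs are involved, since $\nu$ has
compact support.

For a box $I$ of level $i\ge1$ in the $j$-th coordinate, let $\eta_I$ be the
product of $1+\epsilon_J$ over the $i-1$ boxes $J\supsetneq I$ of positive
level. Put $d_I=\epsilon_I\eta_I$ and $w_I=2^{i-1}$. For the box of level
zero put $\eta_I=d_I=w_I=1$. Since $\eta_I$ takes only the values $0$ and
$w_I$, we have
$$\xi_j(z)=\sum_{I\ni z}d_I,\qquad d_I^2=w_I\eta_I,\qquad
K_j^{\theta_j}(z,\zeta)=\sum_{I\ni z,\zeta}w_I,$$
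where the sums include level zero. Let $\mathcal F^j_i$ be generated by the
signs of level less than $i$ in the $j$-th coordinate. If $I$ has level $i$
and $z\in I$, then $\eta_I=\E(\xi_j(z)\mid\mathcal F^j_i)$.

For a product $Q$ of $n$ boxes of levels $i_1,\dots,i_n$, define $d_Q$,
$\eta_Q$ and $w_Q$ as the corresponding products. Let $\mathcal F_Q$ be
generated by $\mathcal F^1_{i_1},\dots,\mathcal F^n_{i_n}$, and let $L_Q$ be
defined like $L$ with the integral restricted to $Q$. Then
$$L=\sum_Q\nu(Q)d_Q,\qquad
\nu(Q)^2d_Q^2=w_Q\,\nu(Q)\,\E(L_Q\mid\mathcal F_Q).$$

Let $q\ge2$. In each coordinate the $d_I$, listed by increasing level, form a
sequence of martingale differences. By the first martingale inequality and
Fubini's theorem, multiplying the terms of $\sum_Q\nu(Q)d_Q$ by signs of
product form changes the $L^q$ norm by a bounded factor. Averaging over such
signs, and applying Khintchine's inequality in each coordinate together with
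Minkowski's inequality, we get
$$\|L\|_{L^q}^2\le C_q\Big\|\sum_Q\nu(Q)^2d_Q^2\Big\|_{L^{q/2}}.$$
Next we apply \eqref{doob} in one coordinate at a time, and obtain
$$\|L\|_{L^q}^2\le C_q\Big\|\sum_Qw_Q\,\nu(Q)L_Q\Big\|_{L^{q/2}}.$$
For $\zeta$ in the support of $\nu$, estimate \eqref{treeupper} and the
hypothesis give
$$\sum_{Q\ni\zeta}w_Q\,\nu(Q)
=\int\prod_{j=1}^nK_j^{\theta_j}(\zeta_j,z_j)\,d\nu(z)\lesssim U^\nu(\zeta)\le1.$$
Therefore $\sum_Qw_Q\nu(Q)L_Q\lesssim L$, and we have shown that
$$\E L^q\le C_q\,\E L^{q/2}.$$
Since $\E L=|\nu|$, it follows that $\E L^q\le C_q|\nu|$ whenever $q$ is a
power of two. Let $q$ be the least power of two with $q\ge p$. Then
$L^p\le L+L^q$, and \eqref{stars} follows.
\end{proof}

The passage from a mixed energy estimate to the next lemma follows
\cite{AMPS}; see also \cite[Section 7.1]{AH}.

\begin{lem}\label{capacitary}
Let $\beta\in L^2$, and assume that
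$\|\one_E\beta\|_2\le\Gamma\capa(E)^{1/2}$ for all compact $E\subset\D^n$.
Then $[\beta]\lesssim\Gamma$.
\end{lem}

\begin{proof}
Let $0\le h\in L^2$ and let $K\subset\D^n$ be compact. The function $Th$ is
continuous on $\D^n$. For $i\in\mathbb Z$ put
$$E_i=\{z\in K:\ Th(z)\ge2^i\},\qquad\nu_i=\nu_{E_i},\qquad c_i=\capa(E_i).$$
The $c_i$ are bounded and vanish for large $i$, so $Y=\sum_i4^ic_i$ is
finite. By hypothesis,
$$\int_K|\beta\,Th|^2\,d\lambda\le4\Gamma^2Y.$$
It therefore suffices to prove $Y\lesssim\|h\|_2^2$.

Let $\varphi_i=\varphi^{\nu_i}$. By the Leibniz rule, \eqref{holpot} and
Lemma \ref{products} with $m=2$, we have $\|\varphi_i^2\|\lesssim c_i^{1/2}$.
Hence, by \eqref{holpot} and \eqref{majorant},
$$\int(U^{\nu_i})^2\,d\nu_l\lesssim\int T|D(\varphi_i^2)|\,d\nu_l
\le\|\varphi_i^2\|\,\|T\nu_l\|_2\lesssim c_i^{1/2}c_l^{1/2}.$$
The Cauchy--Schwarz inequality turns this into
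$\int U^{\nu_i}d\nu_l\lesssim c_i^{1/4}c_l^{3/4}$. For the measure
$\mu=\sum_i2^i\nu_i$ we obtain, by symmetry of the kernel,
$$\mathcal E(\mu)\le2\sum_{i\le l}2^{i+l}\int U^{\nu_i}d\nu_l
\lesssim\sum_{i\le l}2^{(i-l)/2}(4^ic_i)^{1/4}(4^lc_l)^{3/4}\lesssim Y.$$
Finally,
$$Y\le\int Th\,d\mu\le\|h\|_2\,\mathcal E(\mu)^{1/2}\lesssim\|h\|_2\,Y^{1/2},$$
which gives the required bound for $Y$.
\end{proof}

\end{document}
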